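\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Burnside groups of odd exponent]{A short proof that free Burnside groups of odd exponent $n>2000$ are infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the free Burnside group $B(m,n)$ with $m\ge2$ generators is infinite for every odd $n>2000$, and that a nonempty reduced word equal to $1$ in this group contains a $480$th power. The proof is an induction with three hypotheses on an action on a hyperbolic space. It uses neither van Kampen diagrams nor canonical forms.
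\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group of rank $m\ge2$ and let $F^n$ be generated by the $n$th powers of its elements. Burnside \cite{Bur} asked whether the group $B(m,n)=F/F^n$ has to be finite. Novikov and Adian \cite{NA} proved that it is infinite for odd $n\ge4381$, and Adian \cite{Adi} lowered the bound to $665$. Large even exponents were handled by Ivanov \cite{Iva} and Lysenok \cite{Lys96}.

The known proofs impose the relations in stages and control each stage by some form of small cancellation theory. Among them there has been a trade-off between simplicity and the size of the exponent. Ol'shanskii's proof by graded diagrams \cite{Ols} needs $n>10^{10}$. The proof of Delzant and Gromov \cite{DG}, developed by Coulon \cite{Cou}, has a very clear geometric plan, but gives no explicit exponent. Moderate exponents have required long combinatorial inductions. Lysenok \cite{Lys23} reaches $n>2000$ with several tens of inductive statements. Atkarskaya, Rips and Tent \cite{ART} reach $n\ge557$ with canonical forms subject to thirteen hypotheses. Their method has recently been refined to lower the bound further, see the announcement \cite{JR} and the outlines \cite{MMS,MaMi}. The complete proof for $n\ge413$ is reported in \cite{MaMi} to take 167 pages.

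Our aim is to show that the geometric plan can be carried out in a few pages, and with constants small enough for the whole range $n>2000$ of \cite{Lys23}. Two results are used without proof: the existence and basic properties of the injective hull of a metric space (see \ref{ss:hull}), and the existence of an infinite cube-free word.

\section{The inductive condition}\label{s:condition}

Throughout the paper, $n>2000$ is odd.

\subsection{}
For points of a metric space $(X,d)$ put $(x,y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. The space is \emph{$1$-hyperbolic} if all quadruples of points satisfy
\begin{equation}\label{eq:four}
 d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+2,
\end{equation}
or, equivalently,
\begin{equation}\label{eq:gromov}
 (x,y)_w\ge\min\{(x,z)_w,(z,y)_w\}-1.
\end{equation}

\subsection{}\label{ss:hull}
A metric space is \emph{hyperconvex} if a family of closed balls $B(x_i,r_i)$ has a common point whenever $r_i+r_j\ge d(x_i,x_j)$ for all $i,j$. Such a space is geodesic. Any three of its points $x,y,z$ have a \emph{median}, that is, a point $u$ with $(x,y)_u=(y,z)_u=(x,z)_u=0$. Complete $\R$-trees are hyperconvex.

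Every metric space $X$ embeds isometrically in a hyperconvex space, its \emph{injective hull} \cite{Isb}. An isometric action on $X$ extends to the hull, and the hull satisfies \eqref{eq:four} if $X$ does. For these facts see \cite[Proposition 1.3 and Sections 2, 3]{Lan}.

\subsection{}
The \emph{overlap} of two ordered pairs of points is
\begin{equation}\label{eq:overlap}
\begin{aligned}
 \omega(x,y;a,b)&=\tfrac12\bigl(d(x,y)+d(a,b)-d(x,a)-d(y,b)\bigr)\\
 &=(x,a)_z+(y,b)_z-(x,y)_z-(a,b)_z ,
\end{aligned}
\end{equation}
where $z$ is arbitrary. In a tree, a positive overlap is the length of a common subsegment of $[x,y]$ and $[a,b]$, traversed by both in the same direction.

For an isometry $g$ put $\|g\|=\lim d(x,g^kx)/k$. If $(g^{-i}x,g^jx)_x\le\kappa$ for all $i,j\ge0$, then the sequence $d(x,g^kx)-2\kappa$ is superadditive, and therefore
\begin{equation}\label{eq:orbit}
 k\|g\|\le d(x,g^kx)\le k\|g\|+2\kappa\qquad(k\ge0).
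\end{equation}

\subsection{}\label{ss:admissible}
A word is \emph{aperiodic} if it is freely reduced and has no subword $C^{480}$ with $C$ nonempty. Let a quotient $G$ of $F$ act by isometries on a hyperconvex $1$-hyperbolic space $X$ with a base point $e$. A \emph{word pair} is a pair $(ue,uwe)$, where $u\in G$ and $w$ is an aperiodic word. The set of word pairs is invariant under $G$ and under reversal of pairs.

The action is \emph{admissible} if for every $g\in G$ with $g^n\ne1$ there is a point $o\in X$, called an \emph{origin} of $g$, such that the following conditions hold for all $M,N\ge1$.
\begin{itemize}
\item[(A1)] (``Translations are not small'') $\|g\|\ge\frac16$, and $(g^{-i}o,g^jo)_o\le\frac12$ for all $i,j\ge0$.
\item[(A2)] (``Axes overlap little'') $\omega(o,g^No;fo,fg^Mo)\le2\|g\|+2.8$ for every $f\in G$ such that $\langle f,g\rangle$ is not cyclic.
\item[(A3)] (``Aperiodic words stay aperiodic'') $\omega(o,g^No;a,b)\le480\|g\|+2.8$ for every word pair $(a,b)$.
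\end{itemize}

\section{Main results}\label{s:results}

Almost all of the paper is the proof of the following induction step.

\begin{theorem}\label{th:step}
Let $G$ have an admissible action, and let $K$ be generated by the elements $g^n$ with $\|g\|\le5.2$. Then $\bar G=G/K$ has an admissible action such that $\|\bar g\|\le\|g\|/28$ for all $g\in G$. An aperiodic word which is nontrivial in $G$ is nontrivial in $\bar G$.
\end{theorem}

In Section \ref{s:burnside} we iterate it, starting from the Cayley tree of $F$, and obtain the next two theorems.

\begin{theorem}\label{th:limit}
For odd $n>2000$ and $m\ge2$, the group $B(m,n)$ is the direct limit of a sequence $F=G_0\to G_1\to\cdots$ of groups with admissible actions, in which each $G_{j+1}$ is obtained from $G_j$ as in Theorem \ref{th:step}.
\end{theorem}

\begin{theorem}\label{th:main}
Let $n>2000$ be odd and $m\ge2$. Every nonempty freely reduced word equal to $1$ in $B(m,n)$ has a subword $C^{480}$ with $C$ nonempty. Consequently, $B(m,n)$ is infinite.
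\end{theorem}

\subsection*{Some remarks}
Theorem \ref{th:main} is the infiniteness theorem of \cite{Lys23}, with the same range of exponents and the same power $480$ as in \cite[Theorem 4]{Lys23}. Theorem \ref{th:limit} takes the place of the graded presentation in \cite[Theorem 3]{Lys23}. The small cancellation ratio at each step is $80/n$ in both, see \eqref{eq:80}. We do not verify Lysenok's conditions (S0)--(S3) for his particular presentation, nor do we claim that $C$ is one of its periods. That apparatus is what the present proof replaces. We also do not compete with the smaller exponents mentioned in the introduction.

The plan of coning off the short axes, passing to a quotient, rescaling and repeating is due to Delzant and Gromov \cite{DG,Cou}. Section \ref{s:lines} is a quantitative form of the windmill argument of Dahmani, Guirardel and Osin \cite{DGO}, see also \cite{BDD}. It rests on an inequality of Behrstock's type \cite{Beh}. Section \ref{s:cone} gives explicit versions of two familiar facts, the hyperbolicity of a cone-off (compare \cite{KR}) and the bounded geodesic image property (compare \cite{MM}). Closing polygons by bending, in Section \ref{s:bending}, is the technique of Dahmani, Hagen and Sisto \cite{DHS}, also used in \cite{CM,ABM}.

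What we believe to be new is the condition (A1)--(A3), which reproduces itself with small absolute constants, together with two devices that make this possible. First, we pass to the injective hull at each step, so that medians and nearest point projections are exact. Second, we prove (A2), an analogue of the Fine--Wilf theorem \cite{FW}, by a dichotomy. If an axis in the quotient makes no wide turn at a cone point, then the overlap lifts to the previous stage. If it does, then every geodesic running alongside must pass through that cone point. Cone points then serve as letters, much as fragments do in \cite{Lys23}. Their positions are exact distances, so the ``fading effect'' of that paper does not have to be followed through repeated translations.

\section{Preliminaries}\label{s:prelim}

In Sections \ref{s:prelim}--\ref{s:step} we fix an admissible action of $G$ on $X$. An element $g$ is \emph{loxodromic} if $g^n\ne1$. By (A1) this is equivalent to $\|g\|>0$, and also to $g$ having infinite order. The next lemma is the only place where we need $n$ to be odd.

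\begin{lemma}[centralizers]\label{lm:central}
The centralizer $E(g)$ of a loxodromic element $g$ is infinite cyclic and equal to its normalizer. For nontrivial $f\in E(g)$ we have $E(f)=E(g)$.
\end{lemma}

\begin{proof}
If $f$ commutes with $g^k$, $k>0$, then
$\omega(o,g^{kN}o;fo,fg^{kN}o)=d(o,g^{kN}o)-d(o,fo)$ is unbounded in $N$. So $\langle f,g\rangle$ is cyclic by (A2). In particular, a nontrivial $f\in E(g)$ is loxodromic and has a nontrivial power in common with $g$. The first observation, applied to $f$ and to $g$, now gives $E(f)=E(g)$.

Choose a nontrivial $g_0\in E(g)$ with $\|g_0\|$ less than twice the infimum over all such elements. For $f\in E(g)$ the group $\langle f,g_0\rangle$ is cyclic, and its generator must be $g_0^{\pm1}$. Hence $E(g)=\langle g_0\rangle$.

If $f$ normalizes $E(g)$, then $f^2\in E(g)$. If $f^n=1$, then $f$ is a power of $f^2$ because $n$ is odd. Otherwise $f\in E(f^2)=E(g)$.
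\end{proof}

\subsection{Axes}
An \emph{axis} is a pair $A=(g,o)$, where $g$ is loxodromic and $o$ is an origin of $g$. Its translate by $f\in G$ is $fA=(fgf^{-1},fo)$. By \eqref{eq:orbit}, the number $\lambda=\limsup(d(o,g^ko)-k\|g\|)$ lies in $[0,1]$. We give $A$ two formal \emph{ends} $A^\pm$ and put
\[
 d(x,A^\pm)=\limsup_{k\to\infty}\bigl(d(x,g^{\pm k}o)-k\|g\|-\lambda/2\bigr).
\]
The distance between two ends is defined in the same way. We use an upper limit over two independent indices and subtract the correction terms of both ends. This distance may be negative or $-\infty$, and $d(A^-,A^+)=0$.

Inequality \eqref{eq:four} remains true when some of the points are ends. Indeed, the two terms on its left involve independent indices, so the upper limit of their sum is the sum of their upper limits. The triangle inequality also remains true if its middle point is in $X$.

Define the \emph{height} $h=h_A$ and the \emph{position} $p=p_A$ by
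\[
 d(x,A^-)=h(x)+p(x),\qquad d(x,A^+)=h(x)-p(x).
\]
Then $h\ge0$, $h(o)\le\frac12$, $h(gx)=h(x)$ and $p(gx)=p(x)+\|g\|$. The \emph{cylinder} of $A$ is the set $C_A=\{x:h(x)=0\}$.

\begin{lemma}[coordinates]\label{lm:coord}
Let $a,b,z\in X$ and $q=|p(a)-p(b)|$.
\begin{enumerate}
\item $|h(a)-h(b)|+q\le d(a,b)\le h(a)+h(b)+q+2$. If $q>1$, then $d(a,b)\ge h(a)+h(b)+q-2$.
\item $h(z)\le(a,b)_z+h(a)+h(b)+1$.
\item The number $p(z)$ is within $(a,b)_z+1$ of the interval with endpoints $p(a)$, $p(b)$.
\item There is a point $u\in C_A$, a \emph{foot} of $a$, with $p(u)=p(a)$ and $d(a,u)=h(a)$. If $q>1$, then $(a,b)_u\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first inequality holds because $h\pm p$ are $1$-Lipschitz. The other two are \eqref{eq:four} for $a,b,A^-,A^+$, whose three sums are $d(a,b)$ and $h(a)+h(b)\pm q$.

(ii) Apply the first inequality of (i) to $d(a,z)$ and $d(b,z)$, and the second to $d(a,b)$.

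(iii) The first inequality of (i) gives
\begin{equation}\label{eq:ends}
 (a,A^+)_z\ge p(a)-p(z),\qquad (a,A^-)_z\ge p(z)-p(a).
\end{equation}
If $p(z)$ is at distance $s>0$ from the interval, then $(a,b)_z\ge s-1$ by \eqref{eq:gromov}.

(iv) Choose $\varepsilon_k\downarrow0$ and put $r_k^\pm=k\|g\|+\lambda/2\mp p(a)+\varepsilon_k$. If $\varepsilon_k$ decreases slowly enough, then $d(a,g^{\pm k}o)\le h(a)+r_k^\pm$ and $d(g^{-k}o,g^lo)\le r_k^-+r_l^+$. For all large $k,l$, \eqref{eq:orbit} also gives $d(g^{\pm k}o,g^{\pm l}o)\le r_k^\pm+r_l^\pm$. So the ball $B(a,h(a))$ and the balls $B(g^{\pm k}o,r_k^\pm)$ with large $k$ have a common point $u$. It satisfies $d(u,A^\pm)\le\mp p(a)$. Since $h\ge0$, it is a foot of $a$.

If, say, $p(b)>p(a)+1$, then $(a,A^+)_u=0$, while $(b,A^+)_u>1$ by \eqref{eq:ends}. Hence $(a,b)_u\le1$ by \eqref{eq:gromov}.
\end{proof}

\begin{lemma}[projections of cylinders]\label{lm:proj}
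Let $A$ and $B$ be axes of $f$ and $g$, where $f\notin E(g)$. Then $p_A(C_B)$ and $p_B(C_A)$ have diameter at most $\|f\|+2\|g\|+7.8$.
\end{lemma}

\begin{proof}
Put $\omega(A,B)=-\frac12\bigl(d(A^-,B^-)+d(A^+,B^+)\bigr)$. Apply (A2) to the elements $g^ifg^{-j}$ and pass to the limit. This gives $\omega(B,fB)\le2\|g\|+2.8$.

For each end $\xi$ of $B$ we have $d(f\xi,A^\pm)=d(\xi,A^\pm)\mp\|f\|$. So \eqref{eq:four} gives
\[
 d(\xi,f\xi)\le d(\xi,A^-)+d(\xi,A^+)+\|f\|+2 .
\]
If $\omega(A,B)\ge0$, then \eqref{eq:four} also gives $d(B^-,A^+)+d(B^+,A^-)\le2$. Adding these inequalities, we get $\omega(A,B)\le\omega(B,fB)+\|f\|+3$. In any case, therefore,
\[
 \omega(A,B)\le\|f\|+2\|g\|+5.8 .
\]
The same holds with the ends of $A$ interchanged, as we may replace $f$ by $f^{-1}$.

Let $a,b\in C_B$ and $t=p_B(b)-p_B(a)\ge0$. Interchanging the ends of $A$ if necessary, assume $q=p_A(b)-p_A(a)\ge0$. We may assume $q>1$. By Lemma \ref{lm:coord}(i) and the triangle inequality,
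\begin{align*}
 d(b,A^-)+d(a,A^+)&\le d(a,b)+2\le t+4,\\
 d(b,A^+)+d(a,A^-)&\ge d(B^+,A^+)-d(b,B^+)+d(B^-,A^-)-d(a,B^-)\\
 &=t-2\omega(A,B).
\end{align*}
The left sides differ by $2q$, so $q\le\omega(A,B)+2$. This paragraph applies equally with $A$ and $B$ exchanged.
\end{proof}

\section{Short axes}\label{s:lines}

\subsection{Lines and angles}
Call a subgroup $E(g)$ \emph{short} if its generator $g_0$ has $\|g_0\|\le5.2$. In each conjugacy class of short subgroups choose a representative $\langle g_0\rangle$ and an axis $A$ of $g_0$. The translates $fA$ are called \emph{lines}, where we identify $fA$ with $fg_0^kA$. By Lemma \ref{lm:central}, the set $\cY$ of lines is in $G$-equivariant bijection with the set of short subgroups.

Thus a line $Y$ has a stabilizer $E_Y=\langle g_Y\rangle$, a height $h_Y$, a cylinder $C_Y$, and a position $p_Y$ which we fix up to an additive constant. Put $R_Y=\langle g_Y^n\rangle$. These subgroups generate the normal subgroup $K$ of Theorem \ref{th:step}. We measure positions along $Y$ in periods:
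\[
 \pi_Y=p_Y/\|g_Y\|,\qquad \angle_Y(x,y)=|\pi_Y(x)-\pi_Y(y)|.
\]
The number $\angle_Y(x,y)$ is the \emph{angle} of $(x,y)$ at $Y$. The group $R_Y$ shifts $\pi_Y$ by the multiples of $n$. By (A1), the function $\pi_Y$ is $6$-Lipschitz, and $\angle_Y(x,y)>6$ implies $|p_Y(x)-p_Y(y)|>1$.

For a line $Z\ne Y$ let $J_Y(Z)$ be the smallest closed interval containing $\pi_Y(C_Z)$. By Lemma \ref{lm:proj},
\begin{equation}\label{eq:80}
 \text{the length of $J_Y(Z)$ is at most } 2+6(5.2+7.8)=80 .
\end{equation}
Let $I_Y(Z)$ be the closed $12$-neighborhood of $J_Y(Z)$. Its length is at most $104$.

\begin{lemma}\label{lm:behr}
If $Y\ne Z$ and $x\in X$, then $\pi_Y(x)\in I_Y(Z)$ or $\pi_Z(x)\in I_Z(Y)$.
\end{lemma}

\begin{proof}
Suppose $\pi_Y(x)\notin I_Y(Z)$, and let $u$ be a foot of $x$ in $C_Z$. Then $|p_Y(x)-p_Y(u)|>2$, so $h_Z(x)=d(x,u)>h_Y(x)$ by Lemma \ref{lm:coord}(i). This cannot hold together with the symmetric inequality.
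\end{proof}

\begin{lemma}\label{lm:word}
A word pair has angle at most $503$ at every line.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a word pair, ordered so that $q=p_Y(b)-p_Y(a)\ge0$. We may assume $q>1$. Passing to the limit in (A3) gives
\[
 d(a,b)\le h_Y(a)+h_Y(b)-q+2(480\|g_Y\|+2.8).
\]
By Lemma \ref{lm:coord}(i), $q\le480\|g_Y\|+3.8\le503\|g_Y\|$.
\end{proof}

\begin{proposition}[Greendlinger property]\label{pr:green}
Fix $x_0\in X$. There is a function from $K$ to a well-ordered set, called \emph{complexity}, with the following property. For every nontrivial $k\in K$ there are $Y\in\cY$ and $r\in R_Y$ such that $\angle_Y(x_0,kx_0)\ge n-372$ and $rk$ has smaller complexity than $k$.
\end{proposition}

\begin{proof}
We construct an increasing sequence of triples $(H,\cO,W)$. Here $\cO\subset\cY$, the group $H$ is generated by the $R_Y$ with $Y\in\cO$, the sets $\cO$ and $W\subset X$ are $H$-invariant, and
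\begin{itemize}
\item[(W1)] $d(z,W)\le(x,y)_z+4$ for all $x,y\in W$ and $z\in X$;
\item[(W2)] $\pi_Y(W)$ has diameter at most $250$ for every $Y\notin\cO$.
\end{itemize}
The first triple is $(1,\varnothing,\{x_0\})$.

\emph{The next triple.} Let $V=\{x:d(x,W)\le5\}$. Let $\cN$ be the set of lines outside $\cO$ whose cylinders meet $V$, and let $S$ be the union of $V$ and these cylinders. Put
\[
 H^+=\langle H,R_Y:Y\in\cN\rangle,\qquad \cO^+=H^+(\cO\cup\cN),\qquad W^+=H^+S .
\]
For $Y\notin\cO$ let $U_Y$ be the closed $122$-neighborhood of the convex hull of $\pi_Y(W)$. Since $122=30+80+12$, it contains $\pi_Y(V)$ and all $I_Y(Z)$ with $Z\in\cN\setminus\{Y\}$. Its length is at most $494$.

If $Y\notin\cO\cup\cN$, then the length of $U_Y$ is at most $250$. Indeed, if two points of $W$ had angle greater than $6$ at $Y$, then by Lemma \ref{lm:coord}(iv) and (W1) a foot of one of them would lie in $C_Y\cap V$. For $k\in H^+$ we write $U_Y(k)$ for the interval defined in the same way from $kW$.

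\emph{Alignment.} Since $\cN$ is $H$-invariant, any $k\in H^+$ can be written as $r_1\cdots r_sf$ with $f\in H$, $r_i\in R_{Y_i}$ and $Y_i\in\cN$. Take $s$ minimal, so that $r_i\ne1$ and $Y_i\ne Y_{i+1}$. Put
\[
 k_i=r_1\cdots r_i,\quad Z_i=k_{i-1}Y_i=k_iY_i,\quad U_i^-=U_{Z_i}(k_{i-1}),\quad U_i^+=U_{Z_i}(k_i).
\]
Then $U_i^+$ is $U_i^-$ shifted by a nonzero multiple of $n$, so these intervals are more than $104$ apart. Moreover, $I_{Z_i}(Z_{i-1})\subset U_i^-$ and $I_{Z_i}(Z_{i+1})\subset U_i^+$.

Let $x$ be a point of $V$ or of $S\setminus C_{Z_1}$, and let $y$ be a point of $kV$ or of $kS\setminus C_{Z_s}$. We claim that
\begin{equation}\label{eq:align}
 \pi_{Z_i}(x)\in U_i^-,\qquad \pi_{Z_i}(y)\in U_i^+\qquad(1\le i\le s).
\end{equation}
The first inclusion holds for $i=1$. If it holds for $i<s$, then $\pi_{Z_i}(x)\notin I_{Z_i}(Z_{i+1})$, and Lemma \ref{lm:behr} gives it for $i+1$. The second inclusion is symmetric.

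Now take any $x,y\in W^+$. After a translation by $H^+$ we have $x\in S$ and $y\in kS$. We make these choices with $s$ as small as possible. If $s\ge1$, then $x\notin C_{Z_1}$ and $y\notin C_{Z_s}$, so \eqref{eq:align} holds.

\emph{Proof of (W2) for $W^+$.} Let $Y\notin\cO^+$. For each $i$, at least one of $\pi_{Z_i}(x)$, $\pi_{Z_i}(y)$ is outside $I_{Z_i}(Y)$. Hence at least one of $\pi_Y(x)$, $\pi_Y(y)$ lies in $I_Y(Z_i)$. Let $i$ be the largest index with $\pi_Y(x)\in I_Y(Z_i)$, or $0$ if there is none. Then $i=s$ or $\pi_Y(y)\in I_Y(Z_{i+1})$. So both $\pi_Y(x)$ and $\pi_Y(y)$ lie in $U_Y(k_i)$, which has length at most $250$.

\emph{Proof of (W1) for $W^+$.} Let $D=d(z,W^+)>0$. For each $i$, one of $x,y$ has angle greater than $6$ with $z$ at $Z_i$. If $x$ does, then its foot $u\in C_{Z_i}$ satisfies
\[
 (x,u)_z=d(z,u)-(x,z)_u\ge D-1
\]
by Lemma \ref{lm:coord}(iv), and similarly for $y$. Choosing an index $i$ as in the previous paragraph, we obtain $u,v\in k_iS$ with $(x,u)_z,(v,y)_z\ge D-1$. Here $u=x$ if $i=0$, and $v=y$ if $i=s$.

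Choose $u_1\in k_iV$ which is equal to $u$ or lies with $u$ in a cylinder of $k_i\cN$. Choose $u_0\in k_iW$ with $d(u_0,u_1)\le6$. Define $v_1,v_0$ in the same way. Since $X$ is geodesic, $d(z,k_iW)\ge D+5$. In the sequence
\[
 x,\ u,\ u_1,\ u_0,\ v_0,\ v_1,\ v,\ y
\]
any two neighbors have Gromov product at least $D-1$ at $z$. For $u,u_1$ this is Lemma \ref{lm:coord}(ii), for $u_1,u_0$ it is the triangle inequality, and for $u_0,v_0$ it is (W1) for $W$. There are seven steps, so three rounds of \eqref{eq:gromov} give $(x,y)_z\ge D-4$.

\emph{Conclusion.} Number the triples $(H_j,\cO_j,W_j)$ from $j=0$. The set $W_j$ contains $B(x_0,5j)$. Hence each line lies in some $\cO_j$, and $K=\bigcup H_j$. The complexity of $k\ne1$ is the pair $(j,s)$, ordered lexicographically, where $j$ is least with $k\in H_j$ and $s$ is as above for $H=H_{j-1}$. The complexity of $1$ is $(0,0)$.

Take $Y=Y_1$ and $r=r_1^{-1}$. Then $rk$ has smaller complexity than $k$. We have $x_0\in W$, and $\pi_Y(kx_0)\in U_1^+$ by \eqref{eq:align}. Hence $\angle_Y(x_0,kx_0)\ge n-250-122$.
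\end{proof}

\section{The cone-off}\label{s:cone}

\subsection{}
Divide the metric of $X$ by $28$. For each line $Y$ add a new point, the \emph{apex} $Y$, and join it to every point of $C_Y$ by an edge of length $\frac38$. A \emph{chain} is a path made of finitely many whole edges and geodesic segments of $X$. We parametrize it by length and call the parameter \emph{time}. Two consecutive edges meeting at an apex form a \emph{jump}, of length $\frac34$.

Let $X'=X\sqcup\cY$, and let $d'$ be the infimum of the lengths of chains. A prime on a Gromov product, overlap or translation length refers to $d'$. Unprimed quantities refer to the original metric $d$. A chain from $x$ to $y$ is \emph{taut} if its length is less than $d'(x,y)+0.002$.

We consider each $x\in X'$ together with an \emph{anchor} $x^\circ\in X$. This is $x$ itself if $x\in X$, and an arbitrarily chosen point of $C_x$ if $x$ is an apex. We put $\angle_Y(x,y)=\angle_Y(x^\circ,y^\circ)$. If a chain starts at an apex $x$, we may \emph{prolong} it by the edge from $x^\circ$, which then has time $-\frac38$. We do the same at the other end.

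\begin{lemma}[comparison of metrics]\label{lm:compare}
Let $x,y\in X'$ and $a,z\in X$. Then
\begin{enumerate}
\item $d'(x,z)\le d'(x,a)+\bigl((x^\circ,a)_z+2\bigr)/28$;
\item $(x,y)'_z\le\frac38+\bigl((x^\circ,y^\circ)_z+3\bigr)/28$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a chain of length $\rho$ from $x$ to $a$ and prolong it. Let $z_1,\dots,z_r$ be the starting points of its jumps. Put $z_0=x^\circ$ and $z_{r+1}=a$, and let $t_i$ be the time of $z_i$. If the $i$th jump passes through $Z$, then
\[
 d'(x,z)\le t_i+\tfrac34+h_Z(z)/28,\qquad t_{i+1}\ge t_i+\tfrac34+h_Z(z_{i+1})/28 .
\]
Put $s=28(d'(x,z)-\rho)$. By Lemma \ref{lm:coord}(ii),
\[
 (z_i,z_{i+1})_z\ge28\bigl(d'(x,z)-t_{i+1}\bigr)-1\ge s-1+21(r-i).
\]
If $x\in X$, this also holds for $i=0$ by the triangle inequality. If $x$ is an apex, then $z_0=z_1$ and we start from $i=1$. Induction with \eqref{eq:gromov} gives $(z_0,z_{i+1})_z\ge s-2+21(r-i)$. So $(x^\circ,a)_z\ge s-2$, and we let $\rho\to d'(x,a)$.

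(ii) If $x=y$, this is trivial for $x\in X$ and follows from Lemma \ref{lm:coord}(ii) for an apex. Otherwise take a chain of length $\rho$ from $x$ to $y$. It has a point $a\in X$ whose time is within $\frac38$ of $\frac12(\rho+d'(x,z)-d'(y,z))\in[0,\rho]$. Put $s=\frac12(d'(x,z)+d'(y,z)-\rho)-\frac38$. Then $d'(x,a)\le d'(x,z)-s$ and $d'(y,a)\le d'(y,z)-s$. By (i), both $(x^\circ,a)_z$ and $(y^\circ,a)_z$ are at least $28s-2$. So $(x^\circ,y^\circ)_z\ge28s-3$, and we let $\rho\to d'(x,y)$.
\end{proof}

\begin{corollary}\label{co:cone}
\begin{enumerate}
\item The space $X'$ is $1$-hyperbolic.
\item If $\angle_Y(x,y)>6$, then $(x,y)'_Y<0.9$.
\item Let a taut chain run from an apex $Y$ to $x$, and let $Z$ be the first apex on it after $Y$. Then $\pi_Y(x^\circ)$ is within $6$ of $J_Y(Z)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Given $x,y,z,w$, let $u$ be a median of $x^\circ,y^\circ,z^\circ$. By \eqref{eq:gromov}, one of $(x^\circ,w^\circ)_u$, $(y^\circ,w^\circ)_u$ is at most $1$, say the second. Then $(x,z)'_u+(y,w)'_u\le\frac34+\frac7{28}=1$. So the sum of the $d'$-distances from $u$ to the four points is at most $d'(x,z)+d'(y,w)+2$. This sum is at least $d'(x,y)+d'(z,w)$.

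(ii) Apply Lemma \ref{lm:compare}(ii) at a foot of $x^\circ$ in $C_Y$. By Lemma \ref{lm:coord}(iv) we get $(x,y)'_Y\le\frac34+\frac4{28}$.

(iii) We have $Z\ne Y$ by tautness. The case $x=Z$ is clear. Otherwise the chain leaves $Z$ through a point $z\in C_Z$ of time at least $\frac98$. Tautness gives $(z,x)'_Y>1$, so $\angle_Y(z,x)\le6$ by (ii).
\end{proof}

\begin{proposition}[large angles]\label{pr:large}
If $\angle_Y(x,y)>340$, then every taut chain from $x$ to $y$ passes through $Y$. In particular, $d'(x,y)=d'(x,Y)+d'(Y,y)$.
\end{proposition}

\begin{proof}
Suppose that a taut chain avoids $Y$, and prolong it. If $a\in X$ and $\angle_Y(x,a)>6$, then Lemma \ref{lm:compare}(i), applied at a foot of $a$, gives $d'(x,Y)\le d'(x,a)+\frac38+\frac3{28}$. The same holds for $y$. The length of the chain is less than $d'(x,Y)+d'(Y,y)+0.002$, and $2(\frac38+\frac3{28})+0.002<0.97$. Hence there are times $t_0$ and $t_1=t_0+0.97$ such that the points $a\in X$ of the chain satisfy $\angle_Y(x,a)\le6$ up to time $t_0$, and $\angle_Y(a,y)\le6$ from time $t_1$ on.

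At most three jumps meet the time interval $(t_0,t_1)$. Each changes $\pi_Y$ by at most $80$, by \eqref{eq:80}. A segment of $d'$-length $\ell$ changes $\pi_Y$ by at most $168\ell$. If there are at most two such jumps, then
\[
 \angle_Y(x,y)\le12+160+168\cdot0.97<340 .
\]
If there are three, then the middle one lies inside the interval, and $\angle_Y(x,y)\le12+240+168\cdot0.22<340$. Both cases contradict the hypothesis.
\end{proof}

\begin{lemma}\label{lm:survive}
If $f$ is loxodromic and lies in no $E_Y$, then $\|f\|'\ge\frac16$.
\end{lemma}

\begin{proof}
We have $\|f\|>5.2$. Let $A$ be an axis of $f$. By Lemma \ref{lm:proj}, a jump changes $p_A$ by at most $\|f\|+18.2\le\frac34\cdot6\|f\|$. A segment of $d'$-length $\ell$ changes $p_A$ by at most $28\ell\le6\|f\|\ell$. So $p_A$ is $6\|f\|$-Lipschitz for $d'$, while $f$ shifts it by $\|f\|$.
\end{proof}

\section{Lifting polygons}\label{s:bending}

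\subsection{Bending}\label{ss:bend}
The group $\bar G=G/K$ acts on $\bar X=X'/K$, preserving the pseudometric $\bar d(\bar x,\bar y)=\inf_{k\in K}d'(x,ky)$. Gromov products and overlaps of points of $\bar X$ refer to $\bar d$. Images of apices are again called apices. Distinct apices of $\bar X$ are at distance at least $\frac34$.

A \emph{polygon} is a sequence $x_0,\dots,x_l$ in $X'$ with $x_l=kx_0$ and $x_l^\circ=kx_0^\circ$ for some $k\in K$. It is \emph{closed} if $k=1$. Suppose that a side $(x_{i-1},x_i)$ has angle greater than $340$ at $Y$, and let $r\in R_Y$. To \emph{bend} this side is to apply $r$ to the points $x_i,\dots,x_l$ and their anchors.

Bending replaces $k$ by $rk$, and each of the other sides by a $K$-translate. By Proposition \ref{pr:large}, it does not increase $d'(x_{i-1},x_i)$. If the side carries a taut chain, then we bend the chain too, by applying $r$ to its part after $Y$.

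Suppose that the polygon is not closed. Proposition \ref{pr:green}, applied to $x_0^\circ$, gives $Y$ and $r$ such that
\begin{equation}\label{eq:sum}
 \sum_i\angle_Y(x_{i-1},x_i)\ge n-372\ge1629 .
\end{equation}
Bending by $r$ any side with angle greater than $340$ at $Y$ lowers the complexity of $k$. Since $4\cdot340<1629$, \emph{a polygon with at most four sides can be closed by finitely many bendings}.

\begin{proposition}\label{pr:hyp}
The space $\bar X$ is $1$-hyperbolic.
\end{proposition}

\begin{proof}
Lift four cyclically ordered points to a polygon whose sides realize the distances $\bar d$ up to $\varepsilon$, and close it. The sides still realize $\bar d$ up to $\varepsilon$, and the diagonals have $d'\ge\bar d$. Apply Corollary \ref{co:cone}(i) and let $\varepsilon\to0$.
\end{proof}

A pair of points of $X$ is \emph{$\alpha$-flat} if its angles at all lines are at most $\alpha$. An axis $(g,o)$ is \emph{$\alpha$-flat} if all pairs $(g^io,g^jo)$ are.

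\begin{lemma}\label{lm:isom}
If $(x,y)$ is $750$-flat, then $\bar d(\bar x,\bar y)=d'(x,y)$.
\end{lemma}

\begin{proof}
Let $k\in K$. By \eqref{eq:sum}, the polygon $y,x,ky$ can be closed by bending only its second side. Hence $d'(x,y)\le d'(x,ky)$.
\end{proof}

\begin{proposition}[overlaps of flat pairs]\label{pr:flat}
Let the axis $(g,o)$ be $\alpha$-flat and the pair $(a,b)$ be $\beta$-flat, where $\alpha\le750$ and $\alpha+\beta\le1260$. Let $x=o$, $y=g^No$, and let $t\ge1$ be an integer. If $\omega(x,y;ka,kb)\le t\|g\|+2.8$ for all $k\in K$, then $\omega(\bar x,\bar y;\bar a,\bar b)\le t\|\bar g\|+2.8$.
\end{proposition}

\begin{proof}
Denote the last overlap by $\bar\omega$, and assume $\bar\omega>2.8$. By Lemma \ref{lm:isom}, $\|\bar g\|=\|g\|'$.

Translating $(a,b)$ by an element of $K$, form a polygon $x,y,b,a,kx$ whose second and fourth sides realize $\bar d$ up to $0.001$. These two sides cannot both have angle greater than $6$ at a line $Y$. Indeed, Corollary \ref{co:cone}(ii) and the triangle inequality would then give
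\[
 \bar\omega\le(y,b)'_Y+(a,kx)'_Y+0.001<2 .
\]
Since $1629-1260-6>340$, the polygon can be closed by bending only these two sides. So, after another translation of $(a,b)$, we have $\bar\omega\le\omega'(x,y;a,b)+0.001$. It remains to bound $\omega'$.

Let $u$ be a median of $x,y,a$ and let $w$ be a median of $u,y,b$. Since $(y,a)_u=0$, one of $(y,b)_u$, $(a,b)_u$ is at most $1$. By \eqref{eq:overlap}, $(y,b)_u=\omega(x,y;a,b)+(a,b)_u$. In either case,
\[
 d(u,w)=(y,b)_u\le t\|g\|+3.8 .
\]
The triangle inequality and Lemma \ref{lm:compare}(ii) give
\[
 \omega'(x,y;a,b)\le d'(u,w)+(x,a)'_u+(y,b)'_w\le d'(u,w)+\tfrac34+\tfrac6{28}.
\]

We now use the height and position for the axis $(g,o)$. Since $(x,y)_u=(x,y)_w=0$, Lemma \ref{lm:coord}(ii) gives $h(u),h(w)\le2$. So, by Lemma \ref{lm:coord}(i), the distance between any two points of the $\langle g\rangle$-orbits of $u$ and $w$ exceeds the difference of their positions by between $0$ and $6$.

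Let $f=g^{\pm t}$ move $p(u)$ in the direction of $p(w)$. Then $(u,fu)_w\le6+3.8$, and Lemma \ref{lm:compare}(i) gives
\[
 d'(u,w)\le d'(u,fu)+\tfrac{11.8}{28}.
\]
Also $(g^{-i}u,g^ju)_u\le6$ for $i,j\ge0$. By Lemma \ref{lm:compare}(ii) and \eqref{eq:orbit},
\[
 d'(u,fu)\le t\|g\|'+\tfrac34+\tfrac{18}{28}.
\]
Altogether, $\omega'(x,y;a,b)\le t\|g\|'+\frac32+\frac{35.8}{28}<t\|g\|'+2.78$.
\end{proof}

\subsection{Corners}
A chain from $x$ to $y$ is \emph{minimizing} if its length is less than $\bar d(\bar x,\bar y)+0.001$. Such a chain is taut, and it stays minimizing when bent.

A \emph{corner} at an apex $Y$ is a chain consisting of two nontrivial minimizing chains, the first from an apex $x$ to $Y$ and the second from $Y$ to an apex $y$. Let $Z^-$ and $Z^+$ be the apices on it just before and just after $Y$. The \emph{width} of the corner is the distance between the subsets $J_Y(Z^-)$ and $J_Y(Z^+)+n\Z$ of $\R$.

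For points of $\bar X$, we say that $c$ is \emph{between} $a$ and $b$ if $(a,b)_c=0$. An apex $v$ \emph{separates} $a$ and $b$ if every minimizing chain from a lift of $a$ to a lift of $b$ contains a lift of $v$. Then $v$ is between $a$ and $b$. Moreover, by considering chains through a lift of $c$, we get
\begin{equation}\label{eq:collinear}
 \bar d(c,v)=|\bar d(a,c)-\bar d(a,v)|\quad\text{for every $c$ between $a$ and $b$.}
\end{equation}

\begin{proposition}[wide corners separate]\label{pr:corner}
Let $\gamma$ be a corner at $Y$ from $x$ to $y$, of width $\beta>400$, and let $v=\bar Y$. Let $a,b\in\bar X$. Assume that $a=\bar x$ or $(\bar x,a)_v\ge1$, and that $b=\bar y$ or $(\bar y,b)_v\ge1$. Then $v$ separates $a$ and $b$. If $(a,b)$ is the image of a word pair, then $\beta\le527$.
\end{proposition}

\begin{proof}
By Corollary \ref{co:cone}(iii), $\angle_Y(x,y)\ge\beta-12$. So $d'(x,y)=d'(x,Y)+d'(Y,y)$, and $\gamma$ is taut. Bending $\gamma$ at $Y$ shifts $J_Y(Z^+)$ by a multiple of $n$. Bending it at another apex moves the triple $(Z^-,Y,Z^+)$ rigidly. Hence any sequence of bendings turns $\gamma$ into a taut corner of the same width, at a lift of $v$.

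Take a minimizing chain $\sigma$ from a lift of $b$ to a lift of $a$. Form a polygon from $\gamma$, a connecting side, a $K$-translate of $\sigma$, and a second connecting side. The connecting sides are chosen to realize $\bar d$ up to $0.001$. The first is omitted if $b=\bar y$, and the second if $a=\bar x$. Close the polygon, and keep the name $Y$ for the apex of the corner.

The ends of a connecting side have $d'$-Gromov product greater than $0.99$ at $Y$. By Corollary \ref{co:cone}(ii), their angle at $Y$ is at most $6$. So the side coming from $\sigma$ has angle at least $\beta-24>340$ at $Y$, and its chain passes through $Y$. Therefore $\sigma$ contains a lift of $v$.

For the last statement use the word pair in place of $\sigma$. By Lemma \ref{lm:word} and the inequality $503+3\cdot340<1629$, the polygon can be closed without bending this side. Hence $\beta-24\le503$.
\end{proof}

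\begin{corollary}\label{co:two}
A nontrivial element of $\bar G$ fixes at most one apex of $\bar X$.
\end{corollary}

\begin{proof}
Suppose that it fixes $v=\bar Y$ and another apex $w$. The stabilizer of $v$ is generated by $\bar g_Y$, and $\bar g_Y^n=1$. So some power of our element equals $\bar g_Y^i$ with $n/3\le i\le2n/3$. Let $\gamma$ be a minimizing chain from $Y$ to a lift of $w$. Then $\gamma^{-1}$ followed by $g_Y^i\gamma$ is a corner of width at least $n/3-80>400$, with both ends over $w$. So $v$ separates $w$ from itself, which is absurd.
\end{proof}

\section{The induction step}\label{s:step}

\subsection{}\label{ss:lift}
Fix $\bar g\in\bar G$ with $\bar g^n\ne1$. Its preimages in $G$ are loxodromic and lie in no $E_Y$. Let $T$ be the infimum of their $d'$-translation lengths. Among the preimages with $\|g\|'<T+0.0001$, choose $g$ so that $\|g\|$ exceeds the infimum over this set by less than $1$. Let $A=(g,o)$ be an axis of $g$.

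\begin{lemma}[axes which are not flat]\label{lm:bent}
Let $\alpha\in\{600,750\}$. Suppose that some pair of points of $\langle g\rangle o$ has angle greater than $\alpha$ at a line $Y$. Put $v_l=\bar g^l\bar Y$ for $l\in\Z$.
\begin{enumerate}
\item For each $N$ and all sufficiently large $M$, the apices $g^lY$ with $|l|\le N$ lie, in monotone order, on every taut chain from $g^{-M}o$ to $g^Mo$.
\item $\|\bar g\|\ge\frac34$ and $\bar d(v_i,v_j)=|i-j|\,\|\bar g\|$ for all $i,j$.
\item For $i<l<j$ there is a corner of width greater than $\alpha-190$ at a lift of $v_l$, running from a lift of $v_i$ to a lift of $v_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1) and Lemma \ref{lm:coord}(iii), we have $\angle_Y(g^{-i}o,g^jo)>\alpha-18$ for all large $i$ and $j$. Put $x=g^{-M}o$ and $y=g^Mo$ with $M$ large. By Proposition \ref{pr:large}, each taut chain from $x$ to $y$ contains all the apices $g^lY$ with $|l|\le N$. Hence these apices form a set isometric to a subset of $\R$. They are distinct, and consecutive ones are at equal distances. So $d'(Y,g^lY)=|l|\,d'(Y,gY)$. This proves (i) and shows that $\|g\|'=d'(Y,gY)$. Also, $d'(Y,kgY)\ge\|kg\|'\ge T$ for $k\in K$, and thus
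\begin{equation}\label{eq:min}
 d'(Y,gY)<\bar d(v_0,v_1)+0.0001 .
\end{equation}

We claim that $\theta=\angle_Y(x,y)$ is at distance greater than $\alpha-18$ from $n\Z$. Suppose not. Since $\theta>\alpha-18$, it is then within $732$ of a positive multiple of $n$, and $\theta\ge1269$. Put $\tau=\|g_Y\|$, and let $u,w\in C_Y$ be feet of $x,y$. By Lemma \ref{lm:coord}(iv) and (ii), $h_A(u),h_A(w)\le3$. By Lemmas \ref{lm:coord}(i) and \ref{lm:proj}, the number $q=|p_A(u)-p_A(w)|$ satisfies
\[
 \theta\tau-8\le q\le\|g\|+2\tau+7.8 .
\]
Let $f=g^{\pm1}$ move $p_A(u)$ in the direction of $p_A(w)$. Then
\[
 d(w,fu)\le\bigl|\|g\|-q\bigr|+8\le\|g\|-q+4\tau+23.6\le\|g\|-(\theta-4)\tau+31.6 .
\]
For a suitable $r\in R_Y$ we have $d(u,rw)\le732\tau+2$. Hence
\[
 \|fr\|\le d(w,frw)\le\|g\|-533\tau+33.6<\|g\|-1 .
\]
On the other hand, $\|fr\|'\le d'(Y,fY)=\|g\|'$. One of $(fr)^{\pm1}$ is a preimage of $\bar g$, so this contradicts the choice of $g$. The claim is proved.

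Take a chain from $x$ to $y$ of length less than $d'(x,y)+0.0001$. Let $\gamma^\pm$ be its parts between $Y$ and $g^{\pm1}Y$. By \eqref{eq:min} they have length less than $\bar d(v_0,v_1)+0.0002$, so together they form a corner. Apply Corollary \ref{co:cone}(iii) to the parts of the chain from $Y$ to $x$ and from $Y$ to $y$. With the claim and \eqref{eq:80}, it shows that this corner has width greater than $\alpha-18-2(80+6)=\alpha-190>400$.

Suppose that $\bar d(v_0,v_i)=i\,\bar d(v_0,v_1)$ for $1\le i\le N$. Then $\gamma^\pm$ extend to minimizing chains which end over $v_{\pm i}$, for any such $i$. The extensions form corners of the same width. By Proposition \ref{pr:corner}, $v_0$ is between $v_{-1}$ and $v_N$, so the equality also holds for $i=N+1$. Induction on $N$ and translation by powers of $g$ give (ii) and (iii).
\end{proof}

\begin{proposition}\label{pr:step}
The element $\bar g$ has an origin in $\bar X$ satisfying (A1)--(A3), with $\bar e$ as the base point.
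\end{proposition}

\begin{proof}
\emph{Case 1: $A$ is $600$-flat.} We take $\bar o$ as the origin. By Lemma \ref{lm:isom}, the distances $\bar d$ and $d'$ agree on the orbit $\langle g\rangle o$. So $\|\bar g\|\ge\frac16$ by Lemma \ref{lm:survive}. By Lemma \ref{lm:compare}(ii), the Gromov products in (A1) are at most $\frac38+\frac{3.5}{28}=\frac12$.

If $\langle\bar f,\bar g\rangle$ is not cyclic, then $\langle f,g\rangle$ is not cyclic for any preimage $f$ of $\bar f$. Thus (A2) follows from Proposition \ref{pr:flat} with $t=2$ and the $600$-flat pair $(fo,fg^Mo)$. Condition (A3) follows from the same proposition with $t=480$, since word pairs are $503$-flat.

\emph{Case 2: $A$ is not $600$-flat.} Apply Lemma \ref{lm:bent}, with $\alpha=600$ if $A$ is $750$-flat and with $\alpha=750$ otherwise. We take $v_0$ as the origin and put $\tau=\|\bar g\|$. Condition (A1) holds by Lemma \ref{lm:bent}(ii). For the other two conditions we use the following observation.

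\medskip
\noindent\emph{Claim.} If $\omega(v_0,v_N;a,b)>2\tau+2$, then there is an index $i$ with $0<i<N-1$ such that $(v_0,a)_v\ge1$ and $(v_N,b)_v\ge1$ both for $v=v_i$ and for $v=v_{i+1}$.
\medskip

Indeed, $(v_0,a)_{v_i}$ vanishes for $i=0$, is nondecreasing in $i\ge0$, and grows by at most $\tau$ at each step. By \eqref{eq:overlap}, $(v_0,a)_{v_i}+(v_N,b)_{v_i}>2\tau+2$ for all $i$, and the second term vanishes for $i=N$. Take the least $i\ge0$ with $(v_0,a)_{v_i}\ge1$. Then $(v_N,b)_{v_i}>\tau+1$. Hence $i<N-1$ and $(v_N,b)_{v_{i+1}}>1$, which proves the claim.

\emph{Condition (A3).} Let $(a,b)$ be the image of a word pair. If $\alpha=750$, then our corners have width greater than $560$. The claim and Proposition \ref{pr:corner} then give $\omega(v_0,v_N;a,b)\le2\tau+2$.

If $\alpha=600$, then $A$ is $750$-flat. Take $M$ large. By Lemmas \ref{lm:bent}(i) and \ref{lm:isom}, the points $\bar g^{\pm M}\bar o$ can be named $x,y$ so that
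\[
 \bar d(x,y)=\bar d(x,v_0)+\bar d(v_0,v_N)+\bar d(v_N,y).
\]
The triangle inequality gives $\omega(v_0,v_N;a,b)\le\omega(x,y;a,b)$. The right side is at most $480\tau+2.8$ by Proposition \ref{pr:flat}, since $750+503\le1260$.

\emph{Condition (A2).} Let $f\in\bar G$, and put $w_j=fv_j$ and $g_1=f\bar gf^{-1}$. Suppose that $\omega(v_0,v_N;w_0,w_M)>2\tau+2$. We must show that $\langle f,\bar g\rangle$ is cyclic.

Take $i$ as in the claim. By Proposition \ref{pr:corner}, each of $v_i,v_{i+1}$ separates $w_0$ from $w_M$, and also $w_0$ from $v_N$. Put $s=\bar d(w_0,v_i)$. The second separation gives $\bar d(w_0,v_{i+1})=s+\tau$, and then the first gives $s+\tau\le M\tau$. By \eqref{eq:collinear},
\[
 \bar d(w_M,g_1v_i)=\bar d(w_{M-1},v_i)=M\tau-s-\tau .
\]
Also $\bar d(w_0,g_1v_i)\le\bar d(w_0,w_1)+\bar d(w_1,g_1v_i)=\tau+s$. So $g_1v_i$ is between $w_0$ and $w_M$, at distance $s+\tau$ from $w_0$. Applying \eqref{eq:collinear} again, we obtain
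\[
 g_1v_i=v_{i+1}=\bar gv_i .
\]
The two sequences of apices play symmetric roles, so also $\bar gw_j=w_{j+1}=g_1w_j$ for some $j$.

If $v_i\ne w_j$, then $g_1=\bar g$ by Corollary \ref{co:two}. If $v_i=w_j$, then $v_{i+1}=w_{j+1}$. In this case $\bar g^{-i}f\bar g^j$ fixes $v_0$ and $v_1$, so $f\in\langle\bar g\rangle$ by the same corollary. In both cases $f$ lies in the centralizer $E$ of $\bar g$.

It remains to see that $E$ is cyclic. For $c\in E$ we have
\[
 (cv_{\pm L},v_{\pm L})_{cv_0}\ge L\tau-\bar d(v_0,cv_0).
\]
By Proposition \ref{pr:corner}, $cv_0$ separates $v_{-L}$ and $v_L$ for all large $L$. By \eqref{eq:collinear}, the orbit $Ev_0$ is therefore isometric to a subset of $\R$. This subset is discrete, since it consists of apices. The group $E$ acts on it faithfully, by Corollary \ref{co:two}, and the action extends to an isometric action on $\R$. The central element $\bar g$ acts as a nontrivial translation, so all elements of $E$ act as translations. Thus $E$ is isomorphic to a discrete subgroup of $\R$.
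\end{proof}

\begin{proof}[Proof of Theorem \ref{th:step}]
Identify the points of $\bar X$ at distance zero and pass to the injective hull. By \ref{ss:hull} and Proposition \ref{pr:hyp}, we obtain a hyperconvex $1$-hyperbolic space with an isometric action of $\bar G$. By Proposition \ref{pr:step}, this action is admissible. Clearly $\|\bar g\|\le\|g\|'\le\|g\|/28$ for all $g\in G$.

Suppose that an aperiodic word represents a nontrivial element $k\in K$. By Proposition \ref{pr:green}, the word pair $(e,ke)$ has angle at least $1629$ at some line. This contradicts Lemma \ref{lm:word}.
\end{proof}

\section{The Burnside group}\label{s:burnside}

\begin{lemma}\label{lm:base}
The action of $F$ on its Cayley tree, with edges of length $1$ and base point $e=1$, is admissible.
\end{lemma}

\begin{proof}
The tree is hyperconvex and $1$-hyperbolic. A nontrivial element $g$ translates a bi-infinite geodesic by $\|g\|\ge1$. We take for $o$ a vertex of this geodesic, so (A1) is clear.

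If the overlap in (A2) exceeds $\|g\|$, then $g$ and $fgf^{-1}$ agree at some vertex. So they are equal, and $\langle f,g\rangle$ is cyclic. If the overlap in (A3) exceeds $480\|g\|$, then the word defining the word pair contains the $480$th power of a cyclically reduced conjugate of $g$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:limit} and \ref{th:main}]
Start with Lemma \ref{lm:base} and apply Theorem \ref{th:step} repeatedly. We obtain quotients $G_j$ of $F$ with admissible actions. The translation length of an element $g\in F$ at stage $j$ is at most $28^{-j}\|g\|$. It is eventually less than $\frac16$, and then $g^n=1$ in $G_j$ by (A1). All the relations that we impose are $n$th powers. Hence the direct limit of the groups $G_j$ is $B(m,n)$.

By Theorem \ref{th:step}, a nonempty aperiodic word is nontrivial in every $G_j$, and so in $B(m,n)$. This is the first assertion of Theorem \ref{th:main}.

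Finally, there is an infinite word in two letters with no nonempty subword of the form $C^3$ (\cite{Thu}; see also \cite[\S I.3]{Adi}). Write it in two of the free generators. If $u$ and $uw$ are distinct prefixes of this word, then $w$ is nonempty and aperiodic. So the prefixes represent pairwise distinct elements of $B(m,n)$.
\end{proof}

\end{document}
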